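\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Hdg{\mathrm{Hdg}}
\def\NE{\mathrm{NE}}
\def\pt{\mathrm{pt}}
\def\tr{\mathrm{tr}}
\def\ev{\mathrm{ev}}
\def\odd{\mathrm{odd}}
\def\mk{\mathfrak}
\def\mc{\mathcal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\begin{document}

\title[Quantum counting invariants and conic bundles]{Quantum counting invariants and one stabilization of conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dimitrov and Katzarkov proposed to approach the Iskovskikh conjecture on rationality of conic bundles by means of counting invariants. The conjecture is now a theorem of Cavenaghi, Katzarkov, Pomerleano and Zhang. Here we count blocks of quantum cohomology, recording how the even part of a block acts on its odd part, and we study the product of a conic bundle threefold $X$ with a line.

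We prove that $X\times\PP^1$ is rational only if $X$ is rational, with the possible exception of one explicit class of conic bundles, all of which have $b_3=0$. When $2K_S+\Delta$ is effective, every smooth projective model of $X\times\PP^1$ contains the third cohomology of $X$. For an arbitrary threefold with rational first stabilization, the intermediate Jacobian is isogenous to a product of Jacobians.

In the last section we show that the stably rational threefolds of Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer need exactly two additional variables to become rational.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{DK} Dimitrov and Katzarkov attach numbers to a triangulated category by counting its subcategories of a prescribed type. Among the problems at which such counts should be aimed they name the Iskovskikh conjecture \cite{Isk,Sho}. Let $\pi:X\to S$ be a standard conic bundle over a rational surface, with discriminant curve $\Delta$. The conjecture says that, unless $X$ is birational to a smooth cubic threefold,
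\begin{gather}\label{criterion}
X \ \mbox{is rational} \iff |2K_S+\Delta|=\emptyset .
\end{gather}
Shokurov \cite{Sho} proved it for minimal $S$. It was recently proved in general by Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ}, with the help of the theory of atoms \cite{KKPY}.

This paper is about the next question: when is $X\times\PP^1$ rational? The first counterexamples to Zariski's cancellation problem were irrational conic bundles $V$ with $V\times\PP^3$ rational \cite{BCSS}. Shepherd-Barron \cite{SB} showed that $V\times\PP^2$ is already rational, and the case of $V\times\PP^1$ remained open (see \cite{Be}). The method of Clemens and Griffiths \cite{CG} does not apply here, because in a fourfold one can blow up surfaces with arbitrary Albanese variety. Gong and Xu \cite{GX} have proved that the product of a smooth cubic threefold with $\PP^1$ is irrational.

We say that $\pi$ is \textit{of Halphen type} if $b_3(X)=0$ and there is a birational morphism $\sigma:S\to S'$ onto a smooth surface such that
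\begin{gather}\label{halphen}
K_{S'}^2=0, \qquad \sigma_*\Delta\in|-mK_{S'}| \quad \mbox{for some integer} \ m\geq 2 .
\end{gather}
Our main result, proved in Section \ref{section stabilization}, is:

\begin{theorem}\label{main}
Let $\pi:X\to S$ be a standard conic bundle over a rational surface, not of Halphen type (for example, any one with $b_3(X)\neq0$). The following are equivalent:

{\rm (a)} $X\times\PP^1$ is rational;

{\rm (b)} $X$ is rational;

{\rm (c)} $|2K_S+\Delta|=\emptyset$ and $X$ is not birational to a smooth cubic threefold.
\end{theorem}

The new implication is {\rm (a)} $\Rightarrow$ {\rm (c)} outside the case of cubic threefolds. It fails if $\PP^1$ is replaced by $\PP^2$, by \cite{SB}. For $b_3(X)\neq0$ it comes from a statement about all birational models:

\begin{theorem}\label{models}
Let $\pi:X\to S$ be a standard conic bundle over a rational surface with $|2K_S+\Delta|\neq\emptyset$. For every smooth projective fourfold $W$ birational to $X\times\PP^1$ there is an embedding of Hodge structures $H^3(X,\QQ)\subset H^3(W,\QQ)$. In particular
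\begin{gather}\label{minimum}
\min_W b_3(W)=b_3(X)=\Delta\cdot(K_S+\Delta).
\end{gather}
\end{theorem}

In Section \ref{section threefolds} we show that a form of the Clemens--Griffiths criterion survives one stabilization for all threefolds:

\begin{theorem}\label{jacobians}
Let $Y$ be a smooth projective threefold such that $Y\times\PP^1$ is rational. Then the intermediate Jacobian of $Y$ is isogenous to a product of Jacobians of curves.
\end{theorem}

In Section \ref{section examples} we return to the threefolds $V$ of \cite{BCSS} and prove that $V\times\PP^1$ is irrational. These fourfolds fall into infinitely many birational classes, although each of them becomes rational after one more multiplication by $\PP^1$.

The objects which we count are defined in Section \ref{section main definition}. They are the \textit{blocks} of the quantum cohomology of a variety at a generic Hodge parameter. A block has a rank, an odd part, and a label $\epsilon\in\{0,1\}$, which is $0$ when the nilpotent Hodge elements of the block annihilate the odd part. Sections \ref{section first examples}--\ref{section conic} give the following table:
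\begin{gather}\label{table}
\begin{array}{|l|c|c|c|}\hline
\mbox{variety} & \mbox{rank} & \mbox{odd part} & \epsilon\\ \hline
\mbox{point} & 1 & 0 & 0\\ \hline
\mbox{curve $C$ of positive genus} & 2 & H^1(C) & 0\\ \hline
\mbox{surface $Z$, $K_Z$ nef, $b_1(Z)=0$} & \rho(Z)+2 & 0 & 0\\ \hline
\mbox{surface $Z$, $K_Z$ nef, $b_1(Z)\neq0$} & \rho(Z)+2 & H^1(Z)\oplus H^3(Z) & 1\\ \hline
\mbox{conic bundle $X$, $2K_S+\Delta$ nef} & \rho(S)+2 & H^3(X) & 0\\ \hline
\end{array}
\end{gather}
The first four rows are all the blocks which can appear or disappear under birational maps of fourfolds. The last row describes one of the blocks of $X$. If $H^3(X)\neq0$, it has too large a rank to come from a curve, and the wrong label to come from a surface.

Blocks are a coarse version of the Hodge atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. Their behaviour under blow-ups rests on Iritani's theorem \cite{I1,I2}, and the fact that a nef canonical class gives a single block is taken from \cite{KKPY}. That $X$ itself has a block which cannot come from a curve is, in substance, the result of \cite{CKPZ}. We need the exact rank of this block and the fact that it contains all of $H^3(X)$, so Section \ref{section conic} gives a complete proof. The plan of excluding surface centres by quantum cohomology goes back to \cite{KKPY}, and it is used for one stabilization in \cite{GX}. Here the exclusion is made by the label $\epsilon$, which the Hodge--Riemann relations control.

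The following problems are not solved in this paper:
\begin{enumerate}
\item \underline{Halphen type:} Can $X\times\PP^1$ be rational for such $X$? The block in the last row of \eqref{table} then has the same type as the block of an Enriques surface, so our invariants cannot decide.
\item \underline{Polarizations:} Can ``isogenous'' in Theorem \ref{jacobians} be replaced by ``isomorphic as a principally polarized abelian variety''?
\end{enumerate}

\section{Notations}\label{notations}

Varieties are complex. Unless stated otherwise they are smooth, projective and connected. The Picard number of $Y$ is $\rho(Y)$.

We write $H(Y)=H^*(Y,\CC)$ and $(a,b)=\int_Ya\cup b$. For $a\in H^k(Y)$ we put $|a|=k/2$.

By $\Hdg(Y)\subset H(Y)$ we denote the complex span of the rational Hodge classes.

By $G$ we denote the universal Hodge group, that is, the Tannaka group of polarizable rational Hodge structures up to Tate twist (see \cite[Section 3]{I2}). It acts on $H(Y)$, the invariants are $\Hdg(Y)$, and the action determines the decomposition into even and odd parts. Representations of $G$ are semisimple. A polarizable rational Hodge structure embeds into another one of the same weight if and only if the same holds for the complexified representations of $G$.

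The monoid of numerical classes of effective curves in $Y$ is $\NE(Y)$. For a domain $k$, the ring $k[[\NE(Y)]]$ of formal sums $\sum_d f_dQ^d$ with $f_d\in k$ is a domain.

The genus zero Gromov--Witten invariants of class $d$ are denoted by $\langle a_1,\dots,a_n\rangle_d$. We use their standard properties (see \cite{Ma}): the dimension, divisor and fundamental class axioms, and the associativity of the quantum product.

\section{Basics}

\subsection{The quantum product}\label{quantum product}

Fix a basis $\phi_0=1,\phi_1,\dots$ of $\Hdg(Y)$ consisting of homogeneous rational classes. To each $\phi_i$ with $|\phi_i|\neq1$ we attach a variable $t_i$, and we put $\tau=\sum t_i\phi_i$. The quantum product on $H(Y)$ is given by
\begin{gather}\label{product}
(a\star b,c)=\sum_{d\in\NE(Y)}\ \sum_{k\geq0}\frac{Q^d}{k!}\,\langle a,b,c,\underbrace{\tau,\dots,\tau}_{k}\rangle_d .
\end{gather}
No variables are needed for divisor classes, since adding $\tau_2\in H^2(Y)$ to $\tau$ replaces $Q^d$ by $e^{\tau_2\cdot d}Q^d$. We put
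\[
\deg Q^d=c_1(Y)\cdot d,\qquad \deg t_i=1-|\phi_i| .
\]
For homogeneous $a,b$, the coefficient of a homogeneous basis vector $c$ in $a\star b$ has degree $|a|+|b|-|c|$, and it does not depend on $t_0$. Hence these structure constants lie in $\CC[t][[\NE(Y)]]$. The graded $\CC$-algebra which they generate is denoted by $O_Y$.

The product is $G$-equivariant \cite[Lemma 7]{I2}. In particular $\Hdg(Y)\otimes O_Y$ is a central subalgebra. We write $C_v$ for the operator $v\star{}$.

\subsection{Derivatives of eigenvalues}\label{derivatives}

If $|\phi_i|\neq1$, let $\partial_{\phi_i}=\partial/\partial t_i$. If $|\phi_i|=1$, let $\partial_{\phi_i}$ kill the variables $t$ and multiply $Q^d$ by $\phi_i\cdot d$. Let $\Lambda$ be a domain of formal series in $Q$ and $t$ which contains $O_Y$ and the $t_i$ and is stable under these derivations. We define $\partial_v$ for all $v\in\Hdg(Y)\otimes\Lambda$ by $\Lambda$-linearity. Each $\partial_v$ extends uniquely to the algebraic closure $F$ of the fraction field of $\Lambda$. The Euler field is
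\[
E=c_1(Y)+\sum(1-|\phi_i|)\,t_i\phi_i .
\]
The next lemma is well known in the theory of Frobenius manifolds (cf.\ \cite{He}).

\begin{lemma}\label{du}
Let $\chi:\Hdg(Y)\otimes F\to F$ be a homomorphism of $F$-algebras and let $u=\chi(E)$. Then $\partial_vu=\chi(v)$ for all $v\in\Hdg(Y)\otimes\Lambda$.
\end{lemma}
\begin{proof}
All operators are taken on $\Hdg(Y)\otimes F$. Let $U=C_E$ and $\mu(\phi_i)=|\phi_i|\phi_i$. By linearity we may assume that $v$ is a basis vector. The symmetry of the Gromov--Witten invariants and the divisor axiom give $\partial_vC_{\phi_i}=\partial_{\phi_i}C_v$. Hence $\partial_vU=(1-|v|)C_v+\partial_EC_v$. Since $\partial_E$ multiplies a homogeneous series by its degree, $\partial_EC_v=|v|C_v+C_v\mu-\mu C_v$. Therefore
\begin{gather}\label{dU}
\partial_vU=C_v+C_v\mu-\mu C_v .
\end{gather}
Let $p$ be the projector onto the local factor belonging to $\chi$, and let $r$ be its rank. Then $p$ commutes with $U$ and $C_v$, and $\tr(pU)=ru$, $\tr(pC_v)=r\chi(v)$. From $p^2=p$ it follows that $\partial_vp$ interchanges the image and the kernel of $p$, so $\tr((\partial_vp)U)=0$. Also $\tr(p(C_v\mu-\mu C_v))=0$. Now \eqref{dU} gives $r\,\partial_vu=\tr(p\,\partial_vU)=r\chi(v)$.
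\end{proof}

\subsection{Preliminaries from \cite{I1,I2}}\label{iritani}

Let $\varphi:\tilde Y\to Y$ be the blow-up along a smooth connected $\imath:Z\to Y$ of codimension $r\geq2$, with normal bundle $N$ and exceptional divisor $D$. Let $k=\CC(q^{1/(r-1)})$ and $\Omega=k[[\NE(Y)]][[\tilde\tau]]$, where $\tilde\tau$ stands for linear coordinates on $\Hdg(\tilde Y)$. The Novikov variables of $\tilde Y$ and $Z$ are sent to $\Omega$ by
\[
\tilde Q^d\mapsto Q^{\varphi_*d}q^{-D\cdot d},\qquad Q_Z^d\mapsto Q^{\imath_*d}q^{-c_1(N)\cdot d/(r-1)} .
\]
The following is \cite[Theorem 1.1, Corollary 1.2]{I1}, restricted to Hodge parameters by means of \cite[Section 2, Proposition 8, Corollary 11]{I2}.

\begin{theorem}[Iritani]\label{iritani theorem}
There exist $\tau\in\Hdg(Y)\otimes\Omega$ and $\varsigma_0,\dots,\varsigma_{r-2}\in\Hdg(Z)\otimes\Omega$ such that:

{\rm (a)} at $Q=\tilde\tau=0$ their components in $H^2$ do not depend on $q$, and the Jacobian matrix of $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})$ is invertible;

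{\rm (b)} there is a $G$-equivariant isomorphism of $\Omega$-algebras
\[
(H(\tilde Y)\otimes\Omega,\star_{\tilde\tau})\cong(H(Y)\otimes\Omega,\star_\tau)\times\prod_{j=0}^{r-2}(H(Z)\otimes\Omega,\star_{\varsigma_j}).
\]
\end{theorem}

Each product in (b) is obtained from \eqref{product} by a substitution, that is, through a homomorphism from $O_{\tilde Y}$, $O_Y$ or $O_Z$ to $\Omega$.

\begin{lemma}\label{injective}
These homomorphisms are injective.
\end{lemma}
\begin{proof}
For $O_{\tilde Y}$ this holds because $d$ is determined by $\varphi_*d$ and $D\cdot d$.

Consider $O_Z$ and the parameter $\varsigma_j$. Write $\varsigma_j|_{Q=0}=\varsigma^\circ+x$, where $x$ vanishes at $\tilde\tau=0$. By (a) the components of $x$ are part of a system of formal coordinates over $k$. Let $f=\sum f_d(t)Q_Z^d$ be non-zero. Among the classes $\imath_*d$ with $f_d\neq0$ choose one, $\delta$, of least degree with respect to an ample divisor. The coefficient of $Q^\delta$ in the image of $f$ is a finite sum
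\[
\sum_{\imath_*d=\delta}c_d\,e^{x_2\cdot d}f_d(\varsigma^\circ+x),\qquad c_d\in k^\times,
\]
where $x_2$ is the component of $x$ in $H^2(Z)$. Exponentials of distinct linear forms are linearly independent over polynomials, so this sum is not zero. The proof for $O_Y$ is the same.
\end{proof}

\section{Main Definition}\label{section main definition}

\begin{df}\label{blocks}
Let $F$ be an algebraically closed field containing $O_Y$. A \underline{block} of $Y$ is an algebra $B=e\star(H(Y)\otimes F)$, where $e$ is a primitive idempotent of $\Hdg(Y)\otimes F$. The invariant part $B^G$ is a local algebra; let $\mk m$ be its maximal ideal. The \underline{rank} of $B$ is $\dim_FB^G$. We put
\[
\epsilon(B)=0 \ \mbox{ if } \ \mk m\star B^{\odd}=0,\qquad \epsilon(B)=1 \ \mbox{ otherwise}.
\]
The \underline{type} of $B$ consists of $\epsilon(B)$ and the isomorphism class of $B$ as a representation of $G$. We denote by $c(Y)$ the sum of the types of all blocks of $Y$ in the free abelian group generated by types.
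\end{df}

A finite-dimensional local algebra over an algebraically closed field stays local under field extensions. Hence $c(Y)$ does not depend on $F$. The coefficient of a type in $c(Y)$ counts the blocks of that type. The type determines the rank, and it determines the odd part as a representation of $G$.

\begin{prop}[cf.\ \cite{KKPY}]\label{blowup}
If $\tilde Y$ is the blow-up of $Y$ along a smooth connected $Z$ of codimension $r\geq2$, then $c(\tilde Y)=c(Y)+(r-1)\,c(Z)$.
\end{prop}
\begin{proof}
By Lemma \ref{injective} all three terms can be computed over the algebraic closure of the fraction field of $\Omega$. Now apply Theorem \ref{iritani theorem} (b).
\end{proof}

The next formula is a case of the projective bundle theorem of \cite{IK}. It also follows directly from Proposition \ref{blowup}.

\begin{coro}\label{times P1}
$c(Y\times\PP^1)=2\,c(Y)$.
\end{coro}
\begin{proof}
Take a point $p$ on a line $L\subset\PP^3$. Blowing up $p$ and then the strict transform of $L$ gives the same toric threefold $T$ as blowing up $L$ and then the fibre over $p$. Indeed, both subdivide a cone $\langle e_1,e_2,e_3\rangle$ by $u=e_1+e_2$ and $v=e_1+e_2+e_3$ into the cones $\langle e_i,u,v\rangle$, $\langle e_i,e_3,v\rangle$, $i=1,2$. Multiplying by $Y$, we compute $c(Y\times T)-c(Y\times\PP^3)$ in two ways and obtain $2c(Y)+c(Y\times\PP^1)=2c(Y\times\PP^1)$.
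\end{proof}

\section{First examples: curves and surfaces}\label{section first examples}

Here we derive the first four rows of \eqref{table}.

\begin{lemma}\label{nef}
If $K_Y$ is nef, then $Y$ has a single block. For a curve it has $\epsilon=0$. For a surface it has $\epsilon=1$ if and only if $b_1(Y)\neq0$.
\end{lemma}
\begin{proof}
All monomials occurring in the structure constants have non-positive degree. Therefore $H^i\star H^j\subset H^{\geq i+j}\otimes F$. So the classes of positive degree are nilpotent, there is one block, and $\mk m$ is spanned by the Hodge classes of positive degree. On a curve $H^2\star H^1=0$. On a surface, let $\omega$ be ample and $0\neq\gamma\in H^1$. The constant term of $\omega\star\gamma$ is $\omega\cup\gamma$, which is non-zero by the hard Lefschetz theorem. If $b_1=0$, the odd part is zero.
\end{proof}

We call a type \textit{ordinary} if it is the type of a point, of a curve of positive genus, or of a surface with nef canonical class.

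\begin{coro}\label{invariance}
{\rm (a)} If $Y,Y'$ are birational threefolds, then $c(Y)-c(Y')$ involves only types of rank at most $2$.

{\rm (b)} If $W,W'$ are birational fourfolds, then $c(W)-c(W')$ involves only ordinary types. In particular, all blocks of a rational fourfold are of ordinary type.

{\rm (c)} A type with non-zero odd part and $\epsilon=0$ is ordinary only if it is the type of a curve. It then has rank $2$.
\end{coro}
\begin{proof}
By weak factorization \cite{AKMW} and Proposition \ref{blowup}, the difference for birational varieties of dimension $n$ is an integral combination of terms $c(Z)$ with $\dim Z\leq n-2$. This proves (a), since $\dim\Hdg(Z)\leq2$ for points and curves.

By Corollary \ref{times P1}, $c((\PP^1)^n)=2^nc(\pt)$. A surface is birational either to a product $C\times\PP^1$ or to a surface with nef canonical class, and birational maps of surfaces change $c$ by multiples of $c(\pt)$. So $c(Z)$ involves only ordinary types when $\dim Z\leq2$. This proves (b); for the last sentence take $W'=(\PP^1)^4$. Part (c) follows from Lemma \ref{nef}.
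\end{proof}

\section{Counting blocks in threefolds and the intermediate Jacobian}\label{section threefolds}

\begin{prop}\label{positivity}
Let $Y$ be a threefold with $b_1(Y)=0$. Then every block of $Y$ has $\epsilon=0$.
\end{prop}
\begin{proof}
We have $H^{\odd}(Y)=H^3(Y)$, and this space is primitive because $H^5(Y)=0$. Let $J$ be its Weil operator. By the Hodge--Riemann relations, $g(a,b)=(a,Jb)$ is a definite symmetric form on $H^3(Y,\RR)$.

The quantum product is defined over the fraction field $K$ of $\RR[t][[\NE(Y)]]$. A sum of squares of non-zero elements of $K$ is non-zero. To see this, clear denominators and take the lowest term for an additive total order on $\NE(Y)$ which refines an ample degree. Its coefficient is a sum of squares of non-zero real polynomials.

Let $A$ be the algebra spanned over $K$ by the rational Hodge classes, and let $v\in A$ be nilpotent. The operator $C_v$ on $H^3(Y,\RR)\otimes K$ is self-adjoint for $(\ ,\ )$. It commutes with $J$ by $G$-equivariance. So in an orthonormal basis for $\pm g$ it is a symmetric nilpotent matrix. The sum of the squares of its entries is $\tr\,C_v^2=0$, hence $C_v=0$ on $H^3$.

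In characteristic zero the nilradical of $A\otimes\bar K$ is spanned by the nilradical of $A$. Therefore it annihilates $H^3(Y)\otimes\bar K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jacobians}]
Since $Y\times\PP^1$ is rational, $b_1(Y)=0$. By Corollaries \ref{times P1} and \ref{invariance} (b), all blocks of $Y$ are of ordinary type. By Proposition \ref{positivity} and Corollary \ref{invariance} (c), each block with non-zero odd part has the type of a curve $C_i$. Summing over the blocks, we get $H^3(Y)\cong\bigoplus H^1(C_i)$ as representations of $G$. Hence $H^3(Y,\QQ)\cong\bigoplus H^1(C_i,\QQ)(-1)$ as Hodge structures, which is the assertion.
\end{proof}

\section{Counting blocks in conic bundles}\label{section conic}

In this section $\pi:X\to S$ is a standard conic bundle over a rational surface. This means that $\pi$ is flat, $-K_X$ is relatively ample, and $\rho(X)=\rho(S)+1$. We will prove the last row of \eqref{table}:

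\begin{prop}\label{big block}
If $2K_S+\Delta$ is nef, then $X$ has a block of rank $\rho(S)+2$ with $\epsilon=0$, whose even part is $G$-invariant and whose odd part is all of $H^3(X)$.
\end{prop}

\subsection{Preliminaries from \cite{Pr}}\label{conic facts}

The following facts are classical. They are collected in \cite[Sections 1 and 3]{Pr}; for (c) see also \cite{AM,Isk,Sa}.

(a) The curve $\Delta$ is nodal. The fibre of $\pi$ is a smooth conic outside $\Delta$, a pair of lines over a smooth point of $\Delta$, and a double line over a node. The threefold $X$ is rationally connected, and $b_3(X)=2p_a(\Delta)-2=\Delta\cdot(K_S+\Delta)$.

(b) The lines in the fibres define a double cover of $\Delta$ which is \textit{admissible}: over the normalization of each component $C$ it is a connected double cover $\tilde C$, branched exactly at the points lying over nodes of $\Delta$. These covers are the residues of the Brauer class of the generic fibre. If $n_C$ is the number of branch points and $g$ is the geometric genus, adjunction and the Hurwitz formula give
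\begin{gather}\label{hurwitz}
(K_S+\Delta)\cdot C=2g(C)-2+n_C=2\big(g(\tilde C)-g(C)\big)\geq0 .
\end{gather}

(c) Every admissible double cover of a nodal curve on a rational surface comes from a standard conic bundle over that surface, and the residues determine the generic fibre.

(d) If $|2K_S+\Delta|=\emptyset$, then either $X$ is rational, or $p_a(\Delta)=6$ and $X$ is birational to a smooth cubic threefold.

\medskip
Until the end of the section we assume $\Delta\neq\emptyset$, as is the case in Proposition \ref{big block}. We identify $H(S)$ with its pull-back to $X$. Let $f\in H^4(X)$ be the pull-back of the point class, and let $h=K_S-K_X$. Let $\ell$ be the class of a line in a degenerate fibre, so that $h\cdot\ell=1$ and $\pi_*h=2$. As $X$ is rationally connected, $b_1(X)=0$ and all even classes are in $\Hdg(X)$. The projection formula and a count of dimensions give
\[
\Hdg(X)=H(S)\oplus h\cup H(S).
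\]
Over a general very ample curve $C\subset S$, the surface $\pi^{-1}(C)$ is a ruled surface blown up at $\Delta\cdot C$ points. The square of its relative canonical class is therefore $-\Delta\cdot C$. Thus $\pi_*(h\cup h)=-\Delta$, that is,
\begin{gather}\label{classical}
h\cup h=-\tfrac12\,\Delta\cup h+b\,f \qquad\mbox{for some} \ b\in\QQ .
\end{gather}

\subsection{The coefficient ring}

We choose the basis of $\Hdg(X)$ to be the union of a basis of $H(S)$ containing $1$ and $f$ with its product by $h$. The variables attached to $1$ and $f$ are called $t_0$ and $s$. The remaining variables are called $x=(x_1,x_2,\dots)$. A class $d\in\NE(X)$ is determined by $\pi_*d$ and $h\cdot d$, and we write $Q^d=y^{\pi_*d}q^{h\cdot d}$. Then $\deg q=1$ and $\deg s=-1$. We put
\[
\Lambda_0=\CC[q,q^{-1},s,t_0],\qquad \Lambda=\Lambda_0[[x]][[\NE(S)]],
\]
where $y^\beta$ is the monomial of $\beta\in\NE(S)$. It is essential that the elements of $\Lambda_0$ are polynomials in $s$.

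\begin{lemma}\label{polynomial}
The structure constants of $X$ lie in $\Lambda$.
\end{lemma}
\begin{proof}
Fix $\beta\in\NE(S)$. If $\beta\neq0$, choose points $p_1,\dots,p_n\in S$ which lie on no common member of the linear system $|\beta|$. If $\beta=0$, choose two distinct points. No stable map of a class $d$ with $\pi_*d=\beta$ meets all the fibres $\pi^{-1}(p_i)$. Each of these fibres represents $f$. So all invariants of such classes $d$ with at least $n$ insertions of $f$ vanish.

The coefficient of $y^\beta x^\alpha$ in a structure constant is a sum of terms $c\,q^ks^m$. We have just seen that $m<n$, and $k-m$ is fixed by homogeneity. Hence the sum is finite.
\end{proof}

So $\Lambda$ is a ring as in Subsection \ref{derivatives}. Fix an ample divisor $\omega$ on $S$, and call $\omega\cdot\beta+\sum\alpha_i$ the \textit{order} of $y^\beta x^\alpha$. Let $I\subset\Lambda$ be the ideal of series all of whose terms have positive order. Then $\Lambda/I=\Lambda_0$, and $\Lambda$ is complete for the filtration by order. In particular idempotents of a finite free commutative $\Lambda$-algebra lift uniquely modulo $I$, and Nakayama's lemma holds for $I$.

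\subsection{The product along the fibres}

We first describe the moduli space of stable maps of class $\ell$. Its points are the lines in the fibres, so it is finite over $\Delta$. Near a smooth point of $\Delta$ the threefold is analytically the product of a disc with a surface, in which the line is a $(-1)$-curve. There the moduli space is smooth and unobstructed, of the expected dimension one. So the virtual class is the image of the fundamental class of the normalization $\Gamma$ of this curve. Let $p:P\to\Gamma$ be the universal line and $\ev:P\to X$ the evaluation map. Then $\ev_*[P]=[\pi^{-1}(\Delta)]=\Delta$ in $H^2(X)$.

\begin{lemma}\label{fibre product}
Modulo $I$ we have $a\star\gamma=a\cup\gamma$ for all $a\in H(S)$, $\gamma\in H(X)$, and
\begin{gather}\label{relation}
(h-h_+)\star(h-h_-)=0,\qquad h_+=2q+\frac{bf}{4q},\qquad h_-=-2q-\frac{\Delta}{2}-\frac{bf}{4q}.
\end{gather}
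\end{lemma}
\begin{proof}
Modulo $I$ only the classes $k\ell$ contribute, and $\tau=t_0+sf$. For these classes the maps $\pi\circ\ev_i$ do not depend on $i$. So an insertion from $H(S)$ can be moved to another marked point, leaving the class $1$ in its place. For $k>0$ the invariant then vanishes by the fundamental class axiom. This proves the first claim, and it shows that the product modulo $I$ does not depend on $s$.

By the divisor axiom the coefficient of $q^k$ in $h\star h$ is $k^2\ev_*[\overline M_{0,1}(X,k\ell)]^{\rm vir}$ for $k>0$. This cycle has dimension $k+1$, so only $k\leq2$ occur. For $k=1$ it is $\ev_*[P]=\Delta$. For $k=2$, over $S\setminus\Delta$ the stable maps are the smooth fibres. They are unobstructed and the evaluation map is an isomorphism, so the coefficient is $4$. With \eqref{classical} we get
\[
h\star h=-\tfrac12\,\Delta\star h+bf+q\Delta+4q^2 .
\]
This is \eqref{relation}, because $h_++h_-=-\Delta/2$ and $h_+h_-=-4q^2-q\Delta-bf$.
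\end{proof}

Put $\mc H=\Hdg(X)\otimes\Lambda$. The difference $h_+-h_-$ is $4q$ plus a nilpotent element, so it is invertible. Hence $\mc H/I\mc H$ is the product of two copies of $H(S)\otimes\Lambda_0$, on which $h$ acts as $h_+$ and $h_-$ respectively. Let $e_+,e_-\in\mc H$ be the lifts of the two idempotents. By Nakayama's lemma
\begin{gather}\label{splitting}
\mc H=e_+\mc H\oplus(H(S)\otimes\Lambda).
\end{gather}
In particular $e_-\mc H$ is free of rank $n=\rho(S)+2$.

\begin{lemma}\label{odd part}
The idempotent $e_+$ annihilates $H^3(X)\otimes\Lambda$.
\end{lemma}
\begin{proof}
An idempotent matrix which vanishes modulo $I$ is zero, so we work modulo $I$. The classes in $H^{>0}(S)$ annihilate $H^3(X)$. For reasons of degree $h$ acts on $H^3(X)$ as $qM$, where $(M\gamma,\gamma')=\langle\gamma,\gamma'\rangle_\ell$. By \eqref{relation} we have $M^2=4$, and $e_+$ acts as $(M+2)/4$. We must show that $2$ is not an eigenvalue of $M$.

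The operator $M$ is real and preserves the decomposition $H^3=H^{2,1}\oplus H^{1,2}$. So suppose that $M\gamma=2\gamma$ for some non-zero $\gamma\in H^{2,1}(X)$. Put $\alpha=p_*\ev^*\gamma\in H^{1,0}(\Gamma)$. The two-point invariants of class $\ell$ are integrals over $P\times_\Gamma P$. Integrating along the fibres of the two factors gives
\[
2i\int_X\gamma\cup\bar\gamma=i\,\langle\gamma,\bar\gamma\rangle_\ell=i\int_\Gamma\alpha\cup\bar\alpha\ \geq0 .
\]
But $\gamma$ is primitive of type $(2,1)$, so $i\int_X\gamma\cup\bar\gamma<0$ by the Hodge--Riemann relations. This is a contradiction.
\end{proof}

\subsection{The factor $e_-\mc H$ does not split}

Using \eqref{splitting} we write the Euler field as
\[
E=E_++g+E^\flat,\qquad E_+\in e_+\mc H,\quad g\in\Lambda,\quad E^\flat\in H^{>0}(S)\otimes\Lambda .
\]
Modulo $I$ we have $E=h-K_S+t_0-sf$, and $h\equiv h_-$ modulo $e_+\mc H$. Therefore
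\begin{gather}\label{E flat}
E^\flat\equiv-\Big(K_S+\frac{\Delta}{2}\Big)-\Big(s+\frac{b}{4q}\Big)f \pmod I .
\end{gather}

\begin{lemma}\label{vanishing}
Let $2K_S+\Delta$ be nef. If $w\in\Lambda$ satisfies $\partial_{E^\flat}w=kw$ for an integer $k\geq1$, then $w=0$.
\end{lemma}
\begin{proof}
The derivation $\partial_{E^\flat}$ is a $\Lambda$-linear combination of $\partial/\partial s$ and of the $\partial_D$ with $D\in H^2(S)$. These preserve the order of each term. So on the terms of lowest order of $w$ it acts through \eqref{E flat}. Suppose that $w\neq0$, and let $w_0\,y^\beta x^\alpha$ with $0\neq w_0\in\Lambda_0$ be such a term. Then
\[
-\Big(\big(K_S+\tfrac12\Delta\big)\cdot\beta\Big)w_0-\Big(s+\frac{b}{4q}\Big)\frac{\partial w_0}{\partial s}=k\,w_0 .
\]
Let $m$ be the degree of the polynomial $w_0$ in $s$. Comparing the coefficients of $s^m$, we get $k=-(K_S+\frac12\Delta)\cdot\beta-m\leq0$, a contradiction.
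\end{proof}

\begin{proof}[Proof of Proposition \ref{big block}]
Let $F$ be the algebraic closure of the fraction field of $\Lambda$. Let $\chi_1,\dots,\chi_n$ be the characters of $e_-\mc H\otimes F$, each repeated as many times as the dimension of its local factor. We view them as characters of $\mc H\otimes F$ which vanish on $e_+$. Put $u_i=\chi_i(E)$ and $\bar u=\frac1n\sum u_i$. The elements
\[
\bar u=\tfrac1n\tr\,C_{e_-\star E},\qquad w_k=\sum_{i=1}^n(u_i-\bar u)^k=\tr\big(C_{e_-}(C_E-\bar u)^k\big)
\]
lie in $\Lambda$, the traces being taken on $\mc H$.

By Lemma \ref{du} we have $\partial_{E^\flat}u_i=\chi_i(E^\flat)=u_i-g$. Hence $\partial_{E^\flat}(u_i-\bar u)=u_i-\bar u$, and $\partial_{E^\flat}w_k=kw_k$. By Lemma \ref{vanishing}, $w_k=0$ for all $k\geq1$. By Newton's identities all $u_i$ are equal to $\bar u$. Applying Lemma \ref{du} again, we find $\chi_i(v)=\partial_v\bar u$ for all $v$, so the characters $\chi_i$ coincide.

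Thus $e_-$ is a primitive idempotent over $F$. Its block has rank $n=\rho(S)+2$, and its even part is $G$-invariant because all even classes of $X$ are. Its odd part is $H^3(X)\otimes F$ by Lemma \ref{odd part}. Finally, $\epsilon=0$ by Proposition \ref{positivity}.
\end{proof}

\section{One stabilization}\label{section stabilization}

Here we prove Theorems \ref{models} and \ref{main}. The reduction to the nef case is known (see \cite{Isk,CI,CKPZ}). We recall it because we need to follow $b_3$ and the curve $\Delta$.

\begin{lemma}\label{mmp}
Let $|2K_S+\Delta|\neq\emptyset$. There exist a birational morphism $\sigma:S\to S'$ onto a smooth surface and a standard conic bundle $X'\to S'$ with discriminant curve $\Delta'=\sigma_*\Delta$, such that $2K_{S'}+\Delta'$ is nef, $X'$ is birational to $X$, and $b_3(X')=b_3(X)$.
\end{lemma}
\begin{proof}
Suppose that $(2K_S+\Delta)\cdot C<0$ for an irreducible curve $C$. Since $2K_S+\Delta$ is effective, $C^2<0$. If $C\not\subset\Delta$, then $K_S\cdot C<0$ because $\Delta\cdot C\geq0$. If $C\subset\Delta$, then $K_S\cdot C<0$ by \eqref{hurwitz}. So $C$ is a $(-1)$-curve and $\Delta\cdot C\leq1$. Let $\sigma:S\to S'$ be its contraction.

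If $C\not\subset\Delta$, then $\Delta$ maps isomorphically onto $\Delta'$. If $C\subset\Delta$, then \eqref{hurwitz} forces $(K_S+\Delta)\cdot C=0$ and $n_C=2$. So $C$ is contracted to a node of $\Delta'$, the cover is branched on both branches of this node, and $K_S+\Delta=\sigma^*(K_{S'}+\Delta')$.

In both cases $\Delta'$ is nodal, $p_a(\Delta')=p_a(\Delta)$, and the residues form an admissible cover of $\Delta'$. By Subsection \ref{conic facts} (a), (c) there is a standard conic bundle over $S'$ with the same generic fibre and the same $b_3$. The divisor $2K_{S'}+\Delta'=\sigma_*(2K_S+\Delta)$ is effective, so we conclude by induction on $\rho(S)$.
\end{proof}

Let $X'\to S'$ be as in the lemma, and let $T$ be the type of the block of $X'$ given by Proposition \ref{big block}. Its rank is $\rho(S')+2\geq3$. By Corollaries \ref{invariance} (a) and \ref{times P1},
\begin{gather}\label{two blocks}
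X \ \mbox{has a block of type} \ T,\qquad X\times\PP^1 \ \mbox{has at least two blocks of type} \ T .
\end{gather}
Since $b_3(X)=b_3(X')$, the odd part of $T$ is isomorphic to all of $H^3(X)$.

\begin{proof}[Proof of Theorem \ref{models}]
We may assume $b_3(X)\neq0$. Then $T$ has non-zero odd part, $\epsilon=0$, and rank at least $3$. By Corollary \ref{invariance} (c) it is not ordinary. By \eqref{two blocks} and Corollary \ref{invariance} (b), the fourfold $W$ has at least two blocks of type $T$.

We have $b_1(W)=0$, and $H^5(W)\cong H^3(W)$ as representations of $G$ by the hard Lefschetz theorem. Therefore
\[
H^3(X)^{\oplus2}\subset H^{\odd}(W)\cong H^3(W)^{\oplus2}.
\]
By semisimplicity $H^3(X,\QQ)$ embeds into $H^3(W,\QQ)$. The minimum in \eqref{minimum} is attained by $W=X\times\PP^1$.
\end{proof}

\begin{coro}\label{cancellation}
Let $X_i\to S_i$, $i=1,2$, be standard conic bundles over rational surfaces with $|2K_{S_i}+\Delta_i|\neq\emptyset$. If $X_1\times\PP^1$ is birational to $X_2\times\PP^1$, then the intermediate Jacobians of $X_1$ and $X_2$ are isogenous.
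\end{coro}
\begin{proof}
Apply Theorem \ref{models} in both directions, using $H^3(X_i\times\PP^1)=H^3(X_i)$.
\end{proof}

\begin{prop}\label{b3 zero}
If $|2K_S+\Delta|\neq\emptyset$ and $X\times\PP^1$ is rational, then $\pi$ is of Halphen type.
\end{prop}
\begin{proof}
Theorem \ref{models} with $W=\PP^4$ gives $b_3(X)=0$. So $G$ acts trivially on $T$. By \eqref{two blocks} and Corollary \ref{invariance} (b) the type $T$ is ordinary. Its rank is at least $3$, so it is the type of a surface $Z$ with nef canonical class. All the cohomology of $Z$ is then spanned by Hodge classes, and $b_2(Z)=\rho(S')$. Hence $\chi(\mc O_Z)=1$, and Noether's formula gives
\[
K_{S'}^2=10-\rho(S')=10-b_2(Z)=K_Z^2\geq0 .
\]
Write $K=K_{S'}$. By Riemann--Roch $-K$ is effective. From $b_3(X')=0$ we have $K\cdot\Delta'=-\Delta'^2$. Intersecting the nef divisor $2K+\Delta'$ with $\Delta'$ and with $-K$, we obtain
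\[
-\Delta'^2\geq0,\qquad \Delta'^2-2K^2\geq0 .
\]
So $K^2=K\cdot\Delta'=\Delta'^2=0$. By the Hodge index theorem $\Delta'$ is numerically equivalent to $-mK$ for a rational number $m$. As $\rho(S')=10$, there is a $(-1)$-curve $C$ on $S'$. Then $m=\Delta'\cdot C$ is an integer, and $m-2=(2K+\Delta')\cdot C\geq0$. On a rational surface numerical and linear equivalence coincide, so \eqref{halphen} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (c) $\Rightarrow$ (b) is Subsection \ref{conic facts} (d), and (b) $\Rightarrow$ (a) is clear. Assume (a). Then $|2K_S+\Delta|=\emptyset$ by Proposition \ref{b3 zero}. Moreover $X$ is not birational to a smooth cubic threefold, because by \cite{GX} the product of any such cubic with $\PP^1$ is irrational.
\end{proof}

\section{Examples: stably rational conic bundles}\label{section examples}

Let $P(x,t)=x^3+p(t)x+r(t)\in\CC[x,t]$ be irreducible, and assume that its discriminant $a(t)$ with respect to $x$ is square-free of degree at least $5$. Consider the affine threefold
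\begin{gather}\label{V}
V_P:\qquad y^2-a(t)z^2=P(x,t).
\end{gather}
By \cite{BCSS} it is irrational, and by \cite{SB} the product $V_P\times\PP^2$ is rational.

\begin{prop}\label{level two}
The fourfold $V_P\times\PP^1$ is irrational. Thus $V_P\times\PP^k$ is rational if and only if $k\geq2$. Furthermore, the fourfolds $V_P\times\PP^1$ represent infinitely many birational classes.
\end{prop}
\begin{proof}
The projection of $V_P$ to the $(x,t)$-plane has a standard model $X\to S$, where $S$ is a blow-up of $\PP^1\times\PP^1$ \cite{Sa}. The Brauer class of the generic fibre is the symbol $(a,P)$. Along the line $x=\infty$ the function $P$ has a pole of odd order, so the residue there is $a(t)$. Hence the strict transform $C$ of this line is a component of $\Delta$, and $\tilde C$ is the hyperelliptic curve $w^2=a(t)$. Summing \eqref{hurwitz} over the components of $\Delta$, we get
\begin{gather}\label{b3 bound}
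b_3(X)\geq2g(\tilde C)=2\left\lfloor\frac{\deg a-1}{2}\right\rfloor>0 .
\end{gather}
So $X\to S$ is not of Halphen type. As $X$ is irrational, Theorem \ref{main} shows that $X\times\PP^1$ is irrational.

If $\deg a\geq13$, then $b_3(X)\geq12$, so $p_a(\Delta)\neq6$. By Subsection \ref{conic facts} (d) we then have $|2K_S+\Delta|\neq\emptyset$. By \eqref{minimum} the number $b_3(X)$ is a birational invariant of $X\times\PP^1$. It takes arbitrarily large values, by \eqref{b3 bound} and the example below.
\end{proof}

\begin{ex}
{\rm Let $e\geq4$ be an integer not divisible by $3$. The polynomial $P=x^3-3x+t^e$ has no root in $\CC[t]$, so it is irreducible. Its discriminant $-27(t^{2e}-4)$ is square-free. Let $L$ be the function field of the threefold
\[
y^2-(t^{2e}-4)z^2=x^3-3x+t^e .
\]
For independent variables $u_1,u_2$, the field $L(u_1,u_2)$ is purely transcendental over $\CC$, and the field $L(u_1)$ is not.}
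\end{ex}

\end{document}
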